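\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Int}{int}

\title{On hyperbolic rational maps with arbitrary Fatou sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

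\begin{abstract}
In this paper, we attach a finite model at infinity to every hyperbolic rational map, with no assumption on its Fatou set. We show that a quasiconformal stretch of the map closes up to a holomorphic family over the punctured disk, and that this family converges to a tree mapping scheme with post-critically finite return maps. Conversely, every scheme of this kind is a limit of hyperbolic maps, and it determines their dynamics on the Julia set. Luo obtained such models when all Fatou components are finitely connected.

We also prove that a holomorphic family has only finitely many cycles of non-monomial rescaling limits, which answers a question of Luo.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A rational map $f:\hat\C\to\hat\C$ of degree $d\geq 2$ is {\em hyperbolic} when each of its critical orbits tends to an attracting cycle. Such maps fill an open subset of $\Rat_d$, whose components are the {\em hyperbolic components}. Two maps in the same component $\cH$ are {\em J-conjugate}: some quasiconformal map of the sphere conjugates their actions on the Julia sets \cite{MSS83}.

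If these Julia sets are connected, then $\cH$ has a post-critically finite center \cite{McM88}. If they are not, then $\cH$ contains no post-critically finite map, and Luo \cite{Luo20} proposed to look for the center at infinity. Assuming that every Fatou component is finitely connected, he proved that a quasiconformal stretch of $f$ converges to a {\em tree mapping scheme}, that his schemes are all realized, and that they determine $f$ up to J-conjugacy. The assumption excludes, for instance, every polynomial with disconnected Julia set. The search for a model in general is left open in \cite{Luo20}.

The purpose of this paper is to remove the assumption.

\subsection*{Tree mapping schemes}
A tree mapping scheme $(F,R)$ consists of a map $F:\T_0\to\T_1$ from a part of a finite tree to the whole tree, and of rational maps $R_a:\hat\C_a\to\hat\C_{F(a)}$ between spheres placed at the vertices. We work with the schemes that we call {\em trapped} (Definition \ref{defn:trapped}). Here $F$ is a covering of degree $d$ onto a tree $\cS$, the ends of $\cS$ stick out of $\T_0$, and part of every edge eventually leaves $\T_0$. Each end of $\cS$ stands for a disk in the Fatou set, and no Fatou component has to be described as a whole.

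By a {\em holomorphic family} we mean, as in \cite{Kiwi15}, a holomorphic map $t\mapsto f_t$ from a punctured disk to $\Rat_d$ whose coefficients are meromorphic at $t=0$. We stretch $f$ with a complex parameter and prove:

\begin{theorem}\label{thm:cvg}
Let $f\in\cH$ be any hyperbolic rational map of degree $d\geq 2$. The stretch of $f$ is a holomorphic family $f_t\in\cH$, $0<|t|<1$, which passes through $f$. As $t\to0$, it converges to a trapped tree mapping scheme of degree $d$.
\end{theorem}

Call a trapped scheme a {\em center} of $\cH$ if some sequence in $\cH$ converges to it. Thus every hyperbolic component has a center. In the other direction, we have:

\begin{theorem}\label{thm:real}
Every trapped tree mapping scheme of degree $d\geq2$ is the limit of a holomorphic family of hyperbolic rational maps of degree $d$. It is a center of only finitely many hyperbolic components, and any two maps in the union of these components are J-conjugate.
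\end{theorem}

A map is {\em monomial} if it is conjugate to $z^{\pm k}$. A Julia component is of {\em complex type} if it is neither a point nor a Jordan curve.

\begin{theorem}\label{thm:julia}
Let $(F,R)$ be a center of $\cH$, and let $f\in\cH$. If $a$ is a vertex of period $p$, then the return map $R^p|_{\hat\C_a}$ is post-critically finite and hyperbolic. There is a Julia component $K_a$ of $f$, of period $p$, on which $f^p$ is quasiconformally conjugate to the return map on its Julia set.

The assignment $a\mapsto K_a$ is a bijection from the periodic vertices with non-monomial return map to the periodic Julia components of complex type.
\end{theorem}

\begin{remark}
Our stretch and our normal form are variants of those in \cite{Luo20}, and the greater generality has a price. A trapped scheme records some data in the Fatou set, so a component has many centers. We do not single out a canonical one, and we do not claim that every center is the limit of a stretch. By Theorem \ref{thm:julia}, the non-monomial return maps and their periods are nevertheless the same for all centers of $\cH$.
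\end{remark}

\subsection*{Discussion on related work}
The closest work is \cite{Luo20}. We borrow from it the notion of a tree mapping scheme, the form of the stretch, the realization by interpolating along thickened edges, and the use of Dehn twists in the Fatou set to obtain a J-conjugacy. Trees of annuli go back to Shishikura \cite{Shi89}, and covers between trees of spheres were studied by Arfeux \cite{Arf17}.

Cui and Tan \cite{CT11} and Cui and Peng \cite{CP19} decompose a general sub-hyperbolic map along a multicurve, and decide realizability by Thurston obstructions. Their model is topological, and is not obtained as a limit of rational maps. For polynomials, stretching and twisting were introduced by Branner and Hubbard \cite{BH88}; the limits and the twist periods were studied by DeMarco and McMullen \cite{DM08} and by DeMarco and Pilgrim \cite{DP17}.

Our route to convergence differs from that of \cite{Luo20}, where the tree is built first. We show that a suitable number of full twists returns the stretch to the same rational map. Picard's theorem then makes the stretch a single rational map over $\C((t))$. The scheme is read off from the Berkovich line, following Kiwi \cite{Kiwi15}, and it is finite because the valuation is discrete.

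\subsection*{Cycles of rescaling limits}
A {\em rescaling} of period $p$ for a sequence $f_n$ is a sequence of M\"obius maps $M_n$ such that $M_n^{-1}\circ f_n^p\circ M_n$ converges, locally uniformly off a finite set, to a {\em rescaling limit} of degree at least $2$. Two rescalings are {\em dynamically dependent} if, along a subsequence, iterates of $f_n$ carry each to the other with non-constant limits. Otherwise they are {\em independent}.

Kiwi \cite{Kiwi15} bounded the number of independent limits that are not post-critically finite, and asked whether the non-monomial ones are finite in number. Arfeux and Cui \cite{AC16} showed that there can be arbitrarily many. Luo \cite{Luo20} found sequences with infinitely many, and asked whether this can occur in a holomorphic family. The recent finiteness theorems of Favre and Gong \cite{FG26} again concern limits that are not post-critically finite. The discreteness used above settles Luo's question.

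\begin{theorem}\label{thm:rl}
Let $f_t$ be a holomorphic family of degree $d\geq2$. There is a constant $C$ such that, for every sequence $t_n\to0$, the sequence $f_{t_n}$ has at most $C$ dynamically independent rescalings with non-monomial limit.

If the critical values are single valued in $t$, one can take $C=r+2d-1$, where $r$ is the order of vanishing at $t=0$ of the resultant of $f_t$.
\end{theorem}

The resultant is computed with coefficients that are holomorphic at $0$ and do not all vanish there. Benedetto \cite{Ben05} used discreteness in a similar way to study wandering domains. Our argument does not apply to an arbitrary map over the completed field of Puiseux series.

\subsection*{Structure of the paper}
Trapped schemes are introduced in \S\ref{sec:tms} and illustrated in \S\ref{sec:eg}. Theorems \ref{thm:cvg}, \ref{thm:real}, \ref{thm:julia} and \ref{thm:rl} are proved in \S\ref{sec:cvg}, \S\ref{sec:real}, \S\ref{sec:julia} and \S\ref{sec:rl} respectively.

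\section{Tree mapping schemes}\label{sec:tms}

\subsection*{Trapped schemes}
Let $\T_1$ be a finite tree with vertex set $\V_1$ and edge lengths $\ell(e)>0$. Attach to each vertex $a$ a Riemann sphere $\hat\C_a$ and an injection $\xi_a$ from the directions at $a$ into $\hat\C_a$. Its image $\Xi_a$ is the set of {\em marked points}. We write $\xi_a(e)$ and $\xi_a(b)$ for the marked point in the direction of an adjacent edge $e$ or of another vertex $b$.

Let $\T_0\subseteq\T_1$ be a subtree with at least one edge, and let $\V_0=\V_1\cap\T_0$. A {\em tree mapping scheme} $(F,R)$ consists of a continuous map $F:(\T_0,\V_0)\to(\T_1,\V_1)$ that is injective on edges, and of non-constant rational maps $R_a:\hat\C_a\to\hat\C_{F(a)}$, $a\in\V_0$. They must satisfy $R_a\circ\xi_a=\xi_{F(a)}\circ DF_a$ on the directions of $\T_0$. Put
$$
\Omega=\T_1-\T_0,\qquad \cS=F(\T_0),\qquad \W=F(\V_0).
$$
Let $\Xi^0_a$ and $\Xi^\cS_a$ be the sets of marked points in the directions of $\T_0$ and of $\cS$. A vertex $a\in\V_0$ is {\em escaping} if $F(a)$ lies in the set $\partial\cS$ of ends of $\cS$.

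\begin{defn}\label{defn:trapped}
The scheme $(F,R)$ is {\em trapped} if the following conditions hold.
\begin{enumerate}[label=\roman*)]
\item {\em (Covering)} The set $\W$ contains the ends and the branch points of $\cS$, and $F^{-1}(\W)=\V_0$. For each $a\in\V_0$ we have $R_a^{-1}(\Xi^\cS_{F(a)})=\Xi^0_a$. If $a$ is not escaping, all critical points of $R_a$ lie in $\Xi_a^0$.
\item {\em (Local degrees)} For each edge $e=[a,a']$ of $\T_0$, the maps $R_a$ and $R_{a'}$ have the same local degree $\deg e$ at $\xi_a(e)$ and $\xi_{a'}(e)$. The map $F$ is linear on $e$ with slope $\deg e$.
\item {\em (Trapping)} Each end of $\cS$ is an end of $\T_1$ and lies in $\Omega$. Each point of $\T_0\cap\overline\Omega$ is an escaping vertex.
\item {\em (Hyperbolicity)} Each edge of $\T_0$ contains a point that is eventually mapped into $\Omega$.
\end{enumerate}
\end{defn}

We give $\cS$ the vertex set $\W$. An edge $E$ of $\cS$ is then a union of edges of $\T_1$, and $F$ maps each edge of $\T_0$ onto an edge of $\cS$. By i) and ii), the sum $\sum_{F(a)=b}\deg R_a$ equals $\sum_{F(e)=E}\deg e$ for every edge $E$ at $b\in\W$. So it does not depend on $b$. This sum is the {\em degree} $d$ of the scheme.

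The points of $\T_0$ that eventually land in $\Omega$ form an open set, and only countably many orbits meet a vertex. So by iv), each edge $e$ of $\T_0$ contains a closed interval $I_e$ for which there is $k\geq1$ with
\begin{equation}\label{eq:Ie}
F^k(I_e)\subseteq\Omega,\qquad F^j(I_e)\cap\V_1=\emptyset\quad(0\leq j\leq k).
\end{equation}

\begin{prop}\label{prop:pcf}
If $a$ is a vertex of period $p$ of a trapped scheme, then $R^p|_{\hat\C_a}$ is post-critically finite and hyperbolic. Its attracting cycles lie in $\Xi_a$, and every point of $\Xi_a$ lands on one of them.
\end{prop}
\begin{proof}
No vertex $b$ of the cycle is escaping, so $\Xi_b=\Xi_b^0$ by iii). By i), the finite set $\Xi_a$ is forward invariant and contains the critical values of the return map.

Suppose a cycle of marked points contains no critical point, and let $e_j$ be the corresponding edges. Then $F(e_j)\supseteq e_{j+1}$ and $\ell(F(e_j))=\ell(e_j)$. Going around the cycle gives $F(e_j)=e_{j+1}$, contrary to iv). So every cycle in the non-empty set $\Xi_a$ is superattracting, and the statements follow.
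\end{proof}

\subsection*{Traps}
A {\em trap} for a rational map $f$ is a union $Q$ of finitely many, and at least two, open disks with analytic boundaries and disjoint closures, such that $Q$ contains the critical values and $f(\overline Q)\subseteq Q$. We write
$$
L=\hat\C-Q,\qquad L'=f^{-1}(L)\subseteq\Int L .
$$
By the Schwarz lemma, a map with a trap is hyperbolic; this does not use the regularity of $\partial Q$. Its Julia set is $\bigcap_k f^{-k}(L)$ and has zero area.

Let $\Gamma$ be a finite set of non-trivial free homotopy classes in $L$, represented by disjoint simple closed curves. Boundary classes are allowed. The {\em Thurston matrix} $\mathsf M$ of $\Gamma$ has entries $\mathsf M_{\gamma\gamma'}=\sum 1/\deg(f|_\beta)$. The sum runs over the components $\beta$ of the preimage of a curve in $\gamma'$ that lie in the class $\gamma$. The next lemma is a form of the Gr\"otzsch inequality (cf.\ \cite[Appendix B]{McM94}).

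\begin{lem}\label{lem:gr}
We have $\mathsf M^k\to0$ as $k\to\infty$.
\end{lem}
\begin{proof}
Choose disjoint annuli in $L$ of a common modulus $m$, one in each class. Their preimages under $f^k$ are disjoint annuli in $f^{-k}(L)$. Those in the class $\gamma$ have total modulus at least $m\sum_{\gamma'}(\mathsf M^k)_{\gamma\gamma'}$. Every essential curve in $L$ has spherical length at least some $c>0$. So the total modulus is at most $\operatorname{area}(f^{-k}(L))/c^2$, which tends to $0$.
\end{proof}

We also need the usual pull-back argument.

\begin{lem}\label{lem:pb}
Let $Q$ be a trap for $f$, and let $G$ be a map whose iterates are all $K$-quasiregular. Let $\psi_0,\psi_1$ be quasiconformal maps of $\hat\C$, isotopic relative to $\overline Q$, with $G\circ\psi_1=\psi_0\circ f$ on $L'$. Then there is a quasiconformal map $\theta$ with $G\circ\theta=\theta\circ f$ on $L'$ and $\theta=\psi_1$ outside $\Int L'$.
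\end{lem}
\begin{proof}
The map $G:\psi_1(L')\to\psi_0(L)$ is a covering. Lift the isotopy to $L'$, starting from $\psi_1$, and extend it by $\psi_1$ outside $L'$. Repeating this gives homeomorphisms $\psi_k$ with $G\circ\psi_{k+1}=\psi_k\circ f$ on $L'$ and $\psi_{k+1}=\psi_k$ outside $f^{-k}(\Int L)$.

Away from finitely many analytic curves, $\psi_k$ is locally of the form $G^{-j}\circ\psi_i\circ f^j$ with $i\in\{0,1\}$. So the $\psi_k$ are uniformly quasiconformal. They are eventually constant in $k$ at each point of the Fatou set, which is dense. Hence they converge to the required map.
\end{proof}

\subsection*{Limits of rational maps}
\begin{defn}\label{defn:cvg}
Let $(F,R)$ satisfy i)--iii) and have degree $d$. A sequence $f_n\in\Rat_d$ {\em converges} to $(F,R)$ if there are M\"obius maps $M_{a,n}:\hat\C_a\to\hat\C$, $a\in\V_1$, such that, locally uniformly,
\begin{align*}
M_{a,n}^{-1}\circ M_{b,n}&\to\xi_a(b)&&\text{on }\hat\C_b-\{\xi_b(a)\},\quad a\neq b,\\
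M_{F(a),n}^{-1}\circ f_n\circ M_{a,n}&\to R_a&&\text{on }\hat\C_a-\Xi^0_a,\quad a\in\V_0 .
\end{align*}
Convergence of families is defined in the same way.
\end{defn}

For $b\in\W$, let $Y_b$ be the complement in $\hat\C_b$ of the open $\rho$-disks about the points of $\Xi_b^\cS$. We take $\rho$ so small that the closed disks are disjoint. We also ask that, apart from their centers, they contain no point of $\Xi_b$, and no critical value of $R_a$ or point of $R_a(\Xi_a)$ with $F(a)=b$. Then $X_a=R_a^{-1}(Y_{F(a)})$ is the complement of disjoint disks, one about each point of $\Xi_a^0$. It contains $\Xi_a-\Xi_a^0$ in its interior.

\begin{lem}\label{lem:str}
Suppose that $(F,R)$ satisfies {\rm i)--iii)} and that $f_n$ converges to it. For large $n$, the following hold.
\begin{enumerate}
\item The sets $Y_{b,n}=M_{b,n}(Y_b)$ are disjoint. Their complement consists of annuli $B_{E,n}$, one for each edge $E$ of $\cS$.
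\item The preimage of $\bigcup Y_{b,n}$ consists of domains $X_{a,n}$, $a\in\V_0$, with $M_{a,n}^{-1}(X_{a,n})\to X_a$. Their complement consists of annuli $A_{e,n}$, one for each edge $e$ of $\T_0$.
\item The map $f_n:X_{a,n}\to Y_{F(a),n}$ is unbranched unless $a$ is escaping, and $f_n:A_{e,n}\to B_{F(e),n}$ is a covering of degree $\deg e$.
\item The set $Q_n=\bigcup_{b\in\partial\cS}\Int Y_{b,n}$ is a trap. In particular $f_n$ is hyperbolic.
\end{enumerate}
\end{lem}
\begin{proof}
Statement (1) follows from the first limit in Definition \ref{defn:cvg}. The second limit is uniform near $X_a$. So $f_n^{-1}(Y_{F(a),n})$ has a component $X_{a,n}$ close to $M_{a,n}(X_a)$, of degree $\deg R_a$, and unbranched if $a$ is not escaping. The degrees over each $b\in\W$ add up to $d$, so there are no other components. This gives (2). Hence $f_n$ maps $A_{e,n}$ properly onto $B_{F(e),n}$. A proper map between annuli is a covering, and its degree can be read on the boundary. This gives (3), and shows that the critical values lie in $Q_n$.

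Let $b\in\partial\cS$, and let $a$ be the point of $\T_0$ nearest to $b$. By iii), $a$ is escaping, and $M_{a,n}^{-1}(Y_{b,n})$ shrinks to $\xi_a(b)\in\Int X_a$. So $f_n(Y_{b,n})\subseteq\Int Y_{F(a),n}\subseteq Q_n$.
\end{proof}

Let $e=[a,a']$ be an edge of $\T_1$ or of $\cS$. We call a sequence of Jordan curves $\gamma_n$ {\em deep in $e$} if it eventually separates $M_{a,n}(Z)$ from $M_{a',n}(Z')$, for all compact sets $Z\not\ni\xi_a(a')$ and $Z'\not\ni\xi_{a'}(a)$. Every edge has a deep sequence of round circles. We record three observations.
\begin{enumerate}[label=(D\arabic*)]
\item If $e\subseteq\T_0$, curves deep in $e$ are eventually essential in $A_{e,n}$. If $e$ lies in an edge $E$ of $\cS$, they are deep in $E$ and eventually essential in $B_{E,n}$.
\item If $\gamma_n$ is deep in $F(e)$, its preimage in $A_{e,n}$ is deep in $e$. This follows by letting $\rho\to0$ in Lemma \ref{lem:str}.
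\item If $e$ is an edge of $\T_1$ not in $\T_0$, curves deep in $e$ eventually lie in $f_n^{-1}(Q_n)-\overline{Q_n}$. Indeed they miss $\overline{Q_n}$, and in the sphere of the nearest vertex $a\in\V_0$ they shrink to a point of $\Xi_a-\Xi_a^0$.
\end{enumerate}

\section{An example of a trapped scheme}\label{sec:eg}
Consider $f_t(z)=z^2+tz^3$. For small $t$, the basin of infinity is infinitely connected. Take the vertices $x=-1,-\frac12,0,1,2$ on a line, with $M_x(\zeta)=t^{-x}\zeta$. Attach at the vertex $1$ a path $[1,v]\cup[v,v']$ with edge lengths $2$ and $1$, and put $M_v(\zeta)=-1/t+t\zeta$ and $M_{v'}(\zeta)=-1/t+t^2\zeta$. Let $\T_0$ be the union of $[-\frac12,1]$ and this path. The limits are
$$
R_{0\to0}=R_{-1/2\to-1}=\zeta^2,\qquad R_{1\to2}=\zeta^2+\zeta^3,\qquad R_{v\to0}=R_{v'\to-1}=\zeta .
$$
Here $\cS=[-1,2]$, $\W=\{-1,0,2\}$ and $\Omega=[-1,-\frac12)\cup(1,2]$. The escaping vertices are $-\frac12$, $1$ and $v'$. Each edge of $\T_0$ is mapped onto $[-1,0]$ or $[0,2]$, so iv) holds, and the scheme is trapped of degree $3$. The end $2$ stands for a disk about infinity that is mapped into itself. The fixed vertex $0$ stands for the boundary of the immediate basin of the origin.

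\section{From rational map to tree mapping scheme}\label{sec:cvg}

\subsection{The stretch}
Let $f\in\cH$. Choose small disks about the attracting periodic points, with boundaries off the post-critical set. Add much smaller disks about the finitely many post-critical points that are left outside. In this way we obtain a trap $Q=\bigcup D_i$ in which each disk contains at most one critical value.

Fix Riemann maps $\phi_i$ from $D_i$ to the unit disk $\Delta$. Take $\delta>0$ so that the closed annuli $B_i=\{e^{-\delta}\leq|\phi_i|\leq1\}$ miss $f(\overline Q)$ and the critical values. For $\operatorname{Re}u>0$, let $\sigma_u$ be the identity on $L$, and define it in each coordinate $z=\phi_i$ by
$$
\sigma_u(z)=z\exp\bigl(-(u-1)\min\{\delta,\log(1/|z|)\}\bigr).
$$
In logarithmic coordinates, $\sigma_u$ is the map $x+iy\mapsto ux+iy$ on $B_i$. It is conformal off these annuli.

The map $G_u=\sigma_u\circ f$ agrees with $f$ on $L'$. It is holomorphic on $Q$, and $G_u(\overline Q)\subseteq Q$. Pull back the standard structure of $Q$ along the orbits of $G_u$. On $f^{-k}(Q)-f^{-k+1}(Q)$ we have $G_u^k=\sigma_u\circ f^k$. So we obtain a $G_u$-invariant Beltrami coefficient
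$$
\mu_u=\frac{u-1}{u+1}\,\nu,\qquad\|\nu\|_\infty=1,
$$
where $\nu$ is independent of $u$ and vanishes on $Q$.

Let $h_u$ be the quasiconformal map with coefficient $\mu_u$ that fixes three chosen points of $Q$. It depends holomorphically on $u$. The {\em stretch} of $f$ is the family of rational maps
$$
f^u=h_u\circ G_u\circ h_u^{-1}.
$$
We have $f^{u}=f$ for $u=1$. The disks $h_u(D_i)$ show that $f^u$ is hyperbolic.

\subsection{The stretch closes up}
\begin{prop}\label{prop:per}
There is an integer $N\geq2$ with the following property. If $u'=u+2\pi iN/\delta$, then $f^{u'}=f^u$, and $h_{u'}=h_u$ on $\overline Q\cup\partial L'$.
\end{prop}
\begin{proof}
The map $T=\sigma_{1+2\pi i/\delta}$ is a Dehn twist in each $B_i$ and is the identity elsewhere. We have $\sigma_{u'}=\sigma_u\circ T^N$.

The components of the sets $f^{-k}(\partial L)$, $k\geq0$, are pairwise disjoint. So the essential ones represent a finite set $\Gamma$ of classes in $L$. Every essential preimage of a curve in $\Gamma$ is again in $\Gamma$. Let $\mathsf M$ be the Thurston matrix, and let $b_\gamma$ be the number of components of $\partial L$ in the class $\gamma$. The matrix $I-\mathsf M$ is rational, and it is invertible by Lemma \ref{lem:gr}. So we can choose $N$ and $n\in\Z^\Gamma$, all divisible by $d!$, with
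\begin{equation}\label{eq:twist}
n=\mathsf M(n-Nb).
\end{equation}

Choose disjoint annuli in $\Int L$ that represent $\Gamma$. Let $\psi_0$ be the product of the $n_\gamma$-fold Dehn twists in them, with the same handedness as $T$. Then $T^{-N}\circ\psi_0$ is a product of twists in annuli without critical values, and all the exponents are divisible by $d!$. Hence it has a lift $\psi_1$,
$$
f\circ\psi_1=T^{-N}\circ\psi_0\circ f,
$$
that is the identity outside the preimages of these annuli. On a preimage annulus of degree $m$, the exponent is divided by $m$. All preimage annuli lie in $\Int L$. So $\psi_1$ is isotopic relative to $\overline Q$ to the multi-twist with exponents $\mathsf M(n-Nb)$. By \eqref{eq:twist}, this multi-twist is $\psi_0$.

On $L'$ we have $f\circ\psi_1=\psi_0\circ f$. Lemma \ref{lem:pb} with $G=f$ gives a quasiconformal map $\theta$ that commutes with $f$ on $L'$ and equals $\psi_1$ outside $\Int L'$. In particular $\theta$ is the identity on $\overline Q\cup\partial L'$.

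We claim that $G_{u'}\circ\theta=\theta\circ G_u$. This is clear on $L'$. Outside $L'$, the map $f$ takes values in $Q$, where $\psi_0$ and $\theta$ are the identity. So there
$$
G_{u'}\circ\theta=\sigma_u\circ T^N\circ f\circ\psi_1=\sigma_u\circ\psi_0\circ f=G_u=\theta\circ G_u .
$$
Thus $h_{u'}\circ\theta\circ h_u^{-1}$ is a quasiconformal conjugacy from $f^u$ to $f^{u'}$. It is conformal on $h_u(Q)$, hence on the Fatou set, hence almost everywhere. It fixes three points, so it is the identity.
\end{proof}

Put $t=e^{-\delta u/N}$, which ranges over $0<|t|<1$. We write $f_t$ for $f^u$, and $h_t(z)$ for $h_u(z)$ when $z\in\overline Q\cup\partial L'$. The function $t\mapsto h_t(z)$ is holomorphic, and it is constant or omits three values. By Picard's theorem it is meromorphic at $0$.

For $z\in\partial L'$ we have $f_t(h_t(z))=h_t(f(z))$. Taking $2d+1$ points $z$ gives a linear system for the $2d+2$ coefficients of $f_t$. Its rank is $2d+1$ for every $t$, because a rational map of degree $d$ is determined by $2d+1$ values. So the coefficients are given by minors, and $f_t$ is a holomorphic family. It consists of hyperbolic maps and contains $f$, so it lies in $\cH$.

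\subsection{The Berkovich line}\label{subsec:berk}
Let $\LL$ be the completion of the field of Puiseux series in $t$, with absolute value $|\cdot|_\LL$. Let $\bP$ be the Berkovich projective line over $\LL$, with Gauss point $o$. We scale its path metric so that $\log(1/|t|_\LL)=1$.

A holomorphic family $f_t$ defines a map $\ff:\bP\to\bP$. Each type II point $a$ equals $M_a(o)$ for a M\"obius map $M_a$ whose coefficients are meromorphic in a root of $t$. This identifies the directions at $a$ with a sphere $\hat\C_a$, and each direction is an open disk in $\bP$. We use the following standard facts; see \cite{BR10, Ben19} and \cite[\S3]{Kiwi15}, and \cite[\S6.3]{Ber93} for (B2).

\begin{enumerate}[label=(B\arabic*)]
\item For type II points $a\neq b$, the maps $M_{a,t}^{-1}\circ M_{b,t}$ converge to the direction of $b$ at $a$, off the direction of $a$ at $b$. We have $\ff(a)=b$ if and only if $M_{b,t}^{-1}\circ f_t\circ M_{a,t}$ converges off a finite set to a non-constant map $R_a$. This map gives the action on directions, its local degrees are the slopes of $\ff$, and $\sum_{\ff(a)=b}\deg R_a=d$.

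The disk in a direction $z$ is mapped either onto $\bP$, or onto the disk in the direction $R_a(z)$ with degree $\deg_zR_a$. In the second case the convergence is uniform near $z$.
\item Since the residue characteristic is $0$, the preimage of an open disk with at most one critical value is a disjoint union of open disks. They are mapped with degree one if there is no critical value. The preimage of an open annulus without critical values is a disjoint union of open annuli, on each of which $\ff$ is $z\mapsto z^m$ in suitable coordinates.
\end{enumerate}

Call a point of $\PGL_2(\C((t)))\cdot o$ {\em integral}. The integral points are the centers of the tripods spanned by three points of $\mathbb P^1(\C((t)))$. They are the vertices of a simplicial subtree of $\bP$ with edges of length $1$, the Bruhat--Tits tree.

\begin{lem}\label{lem:int}
The map $\ff$ sends integral points to integral points.
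\end{lem}
\begin{proof}
Each direction at an integral point $a$ contains a point of $\mathbb P^1(\C((t)))$. By (B1), some three directions are mapped onto three distinct directions at $\ff(a)$. The images of such points in them span a tripod centered at $\ff(a)$.
\end{proof}

We return to the stretch. Write $f(D_i)\subseteq D_{j(i)}$.

\begin{lem}\label{lem:natrap}
There are disjoint closed disks $\bD_i\subseteq\bP$, with integral boundary points $b_i$, such that $\ff(\bD_i)\subseteq\bD_{j(i)}-\{b_{j(i)}\}$. Their union contains the critical values of $\ff$, and each contains at most one of them.
\end{lem}
\begin{proof}
The map $\kappa_{i,t}=h_t\circ\phi_i^{-1}:\Delta\to\hat\C$ is univalent. Let $M_{i,t}$ be the M\"obius map that agrees with it at $0$ and $\pm\frac12$. It is meromorphic in $t$. The univalent maps $k_{i,t}=M_{i,t}^{-1}\circ\kappa_{i,t}$ fix three points, so they lie in a compact family. Hence there are $\epsilon,C>0$ such that $k_{i,t}(\Delta)\supseteq\{|z|<\epsilon\}$, and $|k_{i,t}(z)|\leq C|z|$ for $|z|<\epsilon$.

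In the coordinates $\kappa_{i,t}$ and $\kappa_{j(i),t}$, the map $f_t$ is $e^\delta t^N\cdot\phi_{j(i)}\circ f\circ\phi_i^{-1}$. Therefore
$$
M_{j(i),t}^{-1}\circ f_t\circ M_{i,t}=O(t^N)\quad\text{uniformly on }|z|<\epsilon .
$$
Its Taylor coefficients in $z$ thus lie in $t^N\C[[t]]$. So $M_{j(i)}^{-1}\circ\ff\circ M_i$ maps $\{|z|_\LL<1\}$ into $\{|z|_\LL\leq|t|_\LL^N\}$. Put
$$
\bD_i=M_i(\{|z|_\LL\leq|t|_\LL\}).
$$
Since $N\geq2$, the inclusion in the statement holds.

The critical values of $f_t$ are the points $\kappa_{i,t}(e^\delta t^N\phi_i(v))$, where $v\in D_i$ is a critical value of $f$. In the coordinate $M_{i,t}$, such a point is $O(t^N)$. So it defines a point of $\bD_i$.

Finally, if $\bD_i$ met $\bD_k$, they would share a point given by a convergent Puiseux series. For small $t$, its value would lie in both $h_t(D_i)$ and $h_t(D_k)$. So $i=k$.
\end{proof}

\subsection{The limiting scheme}
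Let $\cS$ be the convex hull of the points $b_i$, and let $\W$ be the set of its integral points. Then $\W$ is finite and contains the branch points of $\cS$. The ends of $\cS$ are the $b_i$. Put
$$
\T_0=\ff^{-1}(\cS),\qquad\V_0=\ff^{-1}(\W),\qquad F=\ff|_{\T_0}.
$$
Each component of $\bP-\cS$ is an open disk with at most one critical value. By (B2), $\bP-\T_0$ is a disjoint union of open disks, so $\T_0$ is connected. The open annulus around an edge of $\cS$ contains no critical value. By (B2) again, $\T_0$ is a finite tree with vertex set $\V_0$, and $F$ maps each of its edges linearly onto an edge of $\cS$.

Let $\T_1$ be the convex hull of $\T_0\cup\cS$. Its vertex set $\V_1$ consists of $\V_0$, $\W$ and the branch points. The spheres, the markings and the maps $R_a$ are those of \S\ref{subsec:berk}. We replace $N$ by a multiple so that the maps $M_{a,t}$ are single valued, keeping the trees and their vertices.

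\begin{proof}[Proof of Theorem \ref{thm:cvg}]
We first check iii). The connected set $\ff(\bD_i)$ lies in a component of $\bP-\cS$ bounded by $b_{j(i)}$. So $\bD_i$ misses $\T_0$, and $b_i$ is an end of $\T_1$ that lies in $\Omega$. The component of $\bP-\T_0$ containing $\bD_i$ is mapped onto that component of $\bP-\cS$. So its boundary point is mapped to $b_{j(i)}$, and is an escaping vertex. Every component of $\Omega$ contains some $b_i$, and iii) follows.

By Lemma \ref{lem:int}, $\W\cap\T_0\subseteq\V_0$. Together with iii), this gives $\V_1\cap\T_0=\V_0$. Thus $(F,R)$ is a tree mapping scheme.

A direction at $a\in\V_0$ points into $\T_0$ exactly when its image points into $\cS$. Any other direction is a component of $\bP-\T_0$, so it is mapped onto a disk. If $a$ is not escaping, this disk has no critical value, and the degree is one. Now (B1) gives i) and ii), shows that the degree is $d$, and shows that $f_t$ converges to $(F,R)$.

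It remains to prove iv). Let $\mathcal N$ be the set of edges of $\cS$ whose forward orbits stay entirely in $\T_0$. If iv) fails for an edge $e$, then $F(e)\in\mathcal N$. Every $E\in\mathcal N$ is a union of edges $e$ of $\T_0$ with $F(e)\in\mathcal N$, and
\begin{equation}\label{eq:len}
\ell(E)=\sum_{e\subseteq E}\frac{\ell(F(e))}{\deg e}.
\end{equation}
Fix a small $t$ and apply Lemma \ref{lem:str} to $f_t$. The annuli $B_E$ are disjoint, and they are essential in the complement of the trap. Let $\Gamma$ be the set of their classes and $\mathsf M$ its Thurston matrix. Let $x_\gamma$ be the total length of the edges $E\in\mathcal N$ with $B_E$ in the class $\gamma$.

By (D1), $A_e$ and $B_E$ are in the same class whenever $e\subseteq E$. So \eqref{eq:len} and Lemma \ref{lem:str}(3) give $x\leq\mathsf Mx$. Lemma \ref{lem:gr} forces $x=0$. Hence $\mathcal N$ is empty.
\end{proof}

\section{From tree mapping scheme to rational map}\label{sec:real}
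In this section $(F,R)$ is a trapped scheme of degree $d\geq2$.

\subsection{The quasiregular model}\label{subsec:model}
For each vertex $a$ and each adjacent edge $e$, choose a M\"obius coordinate $z_{a,e}$ on $\hat\C_a$ that vanishes at $\xi_a(e)$. If $a$ is interior to an edge $E$ of $\cS$, and $e,e'\subseteq E$ are its two edges along $E$, we require $z_{a,e}z_{a,e'}=1$.

For large real $s$, identify all the spheres with one another by the rules
$$
z_{a,e}\,z_{a',e}=\exp(-s\ell(e)),\qquad e=[a,a'].
$$
This gives M\"obius maps $M_{a,s}:\hat\C_a\to\hat\C$ that satisfy the first limit in Definition \ref{defn:cvg}. By our requirement, the same rule holds for the coordinates $z_{b,E}$, $z_{b',E}$ at the ends of an edge $E=[b,b']$ of $\cS$.

If $x$ is an interior point of $e$ at distance $\lambda$ from $a$, let $C_x$ be the circle $|z_{a,e}|=\exp(-s\lambda)$. For a set $I$ of such points, write $C(I)=\bigcup_{x\in I}C_x$.

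Let $e=[a,a']$ be an edge of $\T_0$, and let $m=\deg e$. Put $z=z_{a,e}$, $z'=z_{a',e}$ and $w=z_{F(a),F(e)}$. For a fixed small $\epsilon$, consider the annulus $\mathcal A_e=\{|z|\leq\epsilon,\ |z'|\leq\epsilon\}$. Since $\ell(F(e))=m\ell(e)$, the maps $M_{F(a),s}\circ R_a\circ M_{a,s}^{-1}$ and $M_{F(a'),s}\circ R_{a'}\circ M_{a',s}^{-1}$ take the forms
$$
w=z^m\exp\alpha(z)\qquad\text{and}\qquad w=z^m\exp\alpha'(z')
$$
on $\mathcal A_e$. Here $\alpha$ and $\alpha'$ are holomorphic on the closed $\epsilon$-disk and do not depend on $s$.

Let $I_e$ be as in \eqref{eq:Ie}. Let $\chi:e\to[0,1]$ be smooth, equal to $0$ between $a$ and $I_e$, and equal to $1$ between $I_e$ and $a'$. Define $G_s$ on $C_x\subseteq\mathcal A_e$ by
$$
w=z^m\exp\bigl((1-\chi(x))\alpha(z)+\chi(x)\alpha'(z')\bigr).
$$
The complement of the annuli $C(I_e)$ has one component $U_a$ for each $a\in\V_0$. On $U_a$ we set
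\begin{equation}\label{eq:Ua}
G_s=M_{F(a),s}\circ R_a\circ M_{a,s}^{-1}.
\end{equation}
The two definitions agree where both apply.

\begin{prop}\label{prop:real}
For large $s$, the map $G_s$ is quasiconformally conjugate to a rational map $g_s$ of degree $d$. As $s\to\infty$, the maps $g_s$ converge to $(F,R)$.
\end{prop}
\begin{proof}
On $C(I_e)$, the exponent in the formula for $w$ has gradient $O(1/s)$ with respect to $\log z$. So $G_s$ is quasiregular, with dilatation $1+O(1/s)$.

We have $|w|\asymp|z|^m$ on $\mathcal A_e$. Fix $b\in\W$ and $y\in\hat\C_b-\Xi_b^\cS$. For large $s$, all preimages of $M_{b,s}(y)$ therefore come from \eqref{eq:Ua} with $F(a)=b$. So $G_s$ has degree $d$.

Let $Q=\bigcup_{b\in\partial\cS}M_{b,s}(\Int Y_b)$. As in Lemma \ref{lem:str}(4), $G_s$ is holomorphic on $Q$, maps $\overline Q$ into $Q$, and has its critical values in $Q$.

Suppose that $x$ stays in a compact subset of $e$ that contains no vertex and no preimage of a vertex. Since $|w|\asymp|z|^m$, the curve $G_s(C_x)$ lies in $C(I)$ for an interval $I$ of length $O(1/s)$ about $F(x)$. By \eqref{eq:Ie}, an iterate of $G_s$, independent of $s$, sends $C(I_e)$ into $C(I')$ for a fixed closed interval $I'$ in the interior of an edge of $\overline\Omega$. As in (D3), the next iterate lies in $Q$.

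So the number of visits of an orbit to the annuli $C(I_e)$ is bounded independently of $s$. Pulling back the standard structure of $Q$ gives an invariant structure of dilatation $1+O(1/s)$. Let $h_s$ straighten it, and put $g_s=h_s\circ G_s\circ h_s^{-1}$.

Choose M\"obius maps $M'_{a,s}$ so that $(M'_{a,s})^{-1}\circ h_s\circ M_{a,s}$ fixes three given points of $\hat\C_a$. These maps tend uniformly to the identity. Any compact subset of $\hat\C_a-\Xi^0_a$ lies in $M_{a,s}^{-1}(U_a)$ for large $s$. So \eqref{eq:Ua} shows that $g_s$ converges to $(F,R)$ with the rescalings $M'_{a,s}$.
\end{proof}

\subsection{J-conjugacy}
\begin{prop}\label{prop:J}
If $f_n$ and $g_n$ both converge to $(F,R)$, then $f_n$ and $g_n$ are J-conjugate for large $n$.
\end{prop}
\begin{proof}
Take $n$ large and drop it from the notation. The superscripts $f$ and $g$ distinguish the objects of Lemma \ref{lem:str} for the two maps.

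{\bf Step 1: Fatou annuli.} We claim that each edge $e$ of $\T_1$ has a deep analytic curve for $g$ that lies in one of the open sets
$$
\Lambda_k=g^{-k}(Q^g)-g^{-k+1}(\overline{Q^g}),\qquad k\geq1.
$$
If $e\not\subseteq\T_0$, this is (D3). If the claim holds for an edge contained in $F(e)$, it holds for $e$ by (D1) and (D2). By \eqref{eq:Ie}, every edge is reached in this way.

So each annulus $B^g_E$ carries a Dehn twist $T_E$ whose support lies in a single $\Lambda_k$.

{\bf Step 2: Matching the spheres.} Put $H_a=M_a^g\circ(M_a^f)^{-1}$. Let $Z_a$ be the complement in $\hat\C_a$ of fixed disks about the points of $\Xi_a$, much smaller than those used before. Then $\Int Z_a$ contains $\partial Y_a$ and $\partial X_a$ whenever these are defined. It contains all of $X_a$ if $a\in\V_0$ is not escaping. Choose a diffeomorphism $\psi$ of $\hat\C$ that equals $H_a$ on $M_a^f(Z_a)$ for every $a\in\V_1$.

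Let $\psi_0$ equal $H_b$ on each $Y_b^f$, $b\in\W$, and equal $\psi$ elsewhere. It differs from $\psi$ only on disjoint disks that miss $\overline{Q^f}$. So the two maps are isotopic relative to $\overline{Q^f}$.

In the rescaled coordinates, $f$ and $g$ are both close to $R_a$ near $X_a$. The map $R_a$ has no critical point on $\partial X_a$, and none on $X_a$ if $a$ is not escaping. On a fixed neighborhood of these sets, $g^{-1}\circ H_{F(a)}\circ f$ thus has a branch that is close to the identity in these coordinates. Cutting off these branches, we perturb $\psi$ to a diffeomorphism $\eta$ with the following properties:
\begin{itemize}
\item $\eta$ is isotopic to $\psi$ relative to $\overline{Q^f}$, and $\eta(X_a^f)=X_a^g$;
\item $g\circ\eta=\psi_0\circ f$ on each $\partial X_a^f$, and on all of $X_a^f$ if $a$ is not escaping.
\end{itemize}

{\bf Step 3: Matching the annuli.} Let $e$ be an edge of $\T_0$, and let $E=F(e)$. The coverings $g\circ\eta$ and $\psi_0\circ f$ from $\overline{A_e^f}$ to $\overline{B_E^g}$ agree on the boundary. Choose an arc $\beta$ that crosses $A_e^f$. For a unique integer $k_e$, the paths $T_E^{-k_e}\circ\psi_0\circ f(\beta)$ and $g\circ\eta(\beta)$ are homotopic with fixed endpoints.

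Then $T_E^{-k_e}\circ\psi_0\circ f$ lifts through $g$ to a map $\psi_1:\overline{A_e^f}\to\overline{A_e^g}$ that agrees with $\eta$ on both boundary curves, and is isotopic to $\eta$ relative to them. Put $\psi_1=\eta$ outside these annuli.

Define $G=T_{F(e)}^{k_e}\circ g$ on each $A_e^g$, and $G=g$ elsewhere. Then $G\circ\psi_1=\psi_0\circ f$ on $f^{-1}(L^f)$, and $\psi_1$ is isotopic to $\psi_0$ relative to $\overline{Q^f}$.

{\bf Step 4: Pulling back.} The twists preserve each set $g^{-k}(Q^g)$. So $G^{-k}(Q^g)=g^{-k}(Q^g)$ for all $k$, and $G=g$ on $J(g)$. For some $k_0$, the map $G$ is holomorphic outside $g^{-k_0}(Q^g)-Q^g$, and an orbit visits this set at most $k_0$ times. So the iterates of $G$ are uniformly quasiregular.

The map $\theta$ of Lemma \ref{lem:pb} sends $\bigcap f^{-k}(L^f)=J(f)$ onto $\bigcap G^{-k}(L^g)=J(g)$. It conjugates $f$ to $g$ on these sets.
\end{proof}

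\subsection{Holomorphic families and finiteness}
\begin{proof}[Proof of Theorem \ref{thm:real}]
Consider the algebraic map $\Phi$ on $\Rat_d\times\PGL_2(\C)^{\V_1}$ that records the coefficients of all the maps $M_{F(a)}^{-1}\circ f\circ M_a$ and $M_a^{-1}\circ M_b$. It takes values in a product of projective spaces.

If coefficients converge, then the maps converge locally uniformly away from the {\em holes}, which are the common zeros of the limiting numerator and denominator \cite[Lemma 4.2]{DeM05}. If the limit map is non-constant, the convergence is not uniform near a hole, because zeros and poles both accumulate there.

Let $\mathcal X$ be the set of points in the target whose entries reduce to $R_a$ with holes in $\Xi_a^0$, and to the constant $\xi_a(b)$ with hole $\xi_b(a)$. This set is finite. Definition \ref{defn:cvg} holds exactly when $\Phi(f_n,(M_{a,n}))$ accumulates only on $\mathcal X$.

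The graph of $\Phi$ is Zariski open and dense in its projective closure. By Proposition \ref{prop:real}, this closure has a point over $\mathcal X$. Take an irreducible algebraic curve in the closure that passes through this point and meets the graph. A local parametrization of the curve gives a holomorphic family converging to $(F,R)$. By Lemma \ref{lem:str}, its members are hyperbolic for small $t$.

By the same lemma, $\mathcal X$ has a semi-algebraic neighborhood $\mathcal U$ such that $f$ is hyperbolic whenever $\Phi(f,(M_a))\in\mathcal U$. The semi-algebraic set $\Phi^{-1}(\mathcal U)$ has finitely many connected components. So $(F,R)$ is a center of only finitely many hyperbolic components. The last assertion follows from Proposition \ref{prop:J} and \cite{MSS83}.
\end{proof}

\section{Julia components}\label{sec:julia}
We begin with an observation that is contained in the work of Pilgrim and Tan \cite{PT00}.

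\begin{lem}\label{lem:three}
Let $Q$ be a trap for $f$, and let $K$ be a periodic Julia component of complex type. Then at least three components of $\hat\C-K$ meet $Q$.
\end{lem}
\begin{proof}
Let $p$ be the period, and suppose that at most two components meet $Q$. The component of $f^{-pk}(L)$ that contains $K$ decreases to $K$. Let $N_k$ be its union with those of its complementary disks that miss $Q$. For large $k$, the sets $N_k\subseteq L$ are all closed disks or all closed annuli, and $N_{k+1}$ lies in $\Int N_k$, essentially in the second case.

The component of $f^{-p}(N_k)$ that contains $K$ is an unbranched cover of $N_k$. It is obtained from the same component of $f^{-p(k+1)}(L)$ as $N_{k+1}$, by filling in disks that miss $Q$. It has as many boundary curves as $N_{k+1}$, so it equals $N_{k+1}$.

The non-escaping set of the covering $f^p:N_{k+1}\to N_k$ is a point for disks and a Jordan curve for annuli. It contains $K$ and lies in $J(f)$, so it equals $K$. This is a contradiction.
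\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
The claim about return maps is Proposition \ref{prop:pcf}. By Propositions \ref{prop:real} and \ref{prop:J}, we may replace $f$ by the model $G=G_s$ for a large $s$. Its Julia set consists of the points that never enter $Q$. This set misses the annuli $C(I_e)$, so each Julia component lies in a single $U_a$. If $a$ is not escaping, then $U_a$ misses $Q$.

Let $a$ have period $p$, and let $J_a$ be the Julia set of the return map. It is connected and misses $\Xi_a$. By \eqref{eq:Ua}, the set $K_a=M_{a,s}(J_a)$ lies in the Julia set of $G$, and $M_{a,s}$ conjugates the return map to $G^p$ on it.

Let $K$ be any Julia component with $G^j(K)\subseteq U_{F^j(a)}$ for all $j$. The orbit of a point of $M_{a,s}^{-1}(K)$ under the return map avoids a neighborhood of $\Xi_a$. By Proposition \ref{prop:pcf}, the point lies in $J_a$. So $K\subseteq K_a$. This applies to the component that contains $K_a$. Hence $K_a$ is a Julia component, and it has period $p$. The map $a\mapsto K_a$ is injective because the $U_a$ are disjoint. Also, $J_a$ is a Jordan curve exactly when the return map is monomial.

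Now let $K$ be a periodic component of complex type. Each $K_j=G^j(K)$ is of complex type, since $G:K_j\to K_{j+1}$ is an unbranched covering. Let $K_j\subseteq U_{a_j}$. By Lemma \ref{lem:three}, $K_j$ separates three disks of $Q$ from one another. These disks correspond to three ends of $\cS$; let $b_j$ be the center of their tripod.

By \eqref{eq:Ua}, for each direction of $\cS$ at $F(a_j)$, the disks of $Q$ in that direction lie in a single disk that misses $G(U_{a_j})\supseteq K_{j+1}$. So the three ends chosen for $K_{j+1}$ lie in distinct directions at $F(a_j)$. That is, $b_{j+1}=F(a_j)$. In particular $a_j$ is not escaping.

Similarly, the disks of $Q$ in one direction at $a_j$ lie in a single component of $\hat\C-U_{a_j}$, and so $b_j=a_j$. Therefore $a_{j+1}=F(a_j)$ for all $j$. Hence $a_0$ is periodic and $K=K_{a_0}$.
\end{proof}

\section{Cycles of rescaling limits}\label{sec:rl}
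Let $f_t$ be a holomorphic family of degree $d\geq2$. After replacing $t$ by a root of $t$, we may assume that its critical values are single valued. Then the critical values of every iterate are meromorphic functions of $t$. We use the notation of \S\ref{subsec:berk}, and we let $r$ be the order of the resultant.

\begin{lem}\label{lem:rlint}
Let $M_n$ be a rescaling of period $p$ for $f_{t_n}$ with a non-monomial limit $g$. Then there is an integral point $a$, fixed by $\ff^p$ with return map $g$, such that $M_n^{-1}\circ M_{a,t_n}\to\mathrm{id}$ along a subsequence.
\end{lem}
\begin{proof}
A map of degree at least $2$ with only two post-critical points is monomial. So some iterate $g^k$ has three distinct critical values $y_1,y_2,y_3$. The maps $g_n=M_n^{-1}\circ f_{t_n}^{pk}\circ M_n$ converge to $g^k$ off a finite set.

We claim that each $y_i$ is a limit of critical values of $g_n$. Otherwise, along a subsequence, a disk $D$ about $y_i$ contains none of them. Take a small round annulus $A$ about a critical point of $g^k$ over $y_i$, such that the convergence is uniform on $A$ and $g^k(\overline A)\subseteq D$. For large $n$, the annulus $A$ lies in one component of $g_n^{-1}(D)$, so $g_n$ is injective on $A$. By Hurwitz's theorem $g^k$ is injective on $A$, which is false.

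So along a subsequence there are meromorphic functions $v_i(t)$ with $M_n^{-1}(v_i(t_n))\to y_i$. Let $M_{a,t}$ be the M\"obius map that sends $y_i$ to $v_i(t)$, and let $a=M_a(o)$. This point is integral, and $M_n^{-1}\circ M_{a,t_n}\to\mathrm{id}$. The family $M_{a,t}^{-1}\circ f_t^p\circ M_{a,t}$ has a limit as $t\to0$, and this limit must be $g$. The lemma follows from (B1).
\end{proof}

\begin{prop}\label{prop:count}
At most $r+2d-1$ cycles of integral points have a return map of degree at least $2$.
\end{prop}
\begin{proof}
Let $\Lambda$ be the convex hull of $\{o\}\cup\ff^{-1}(o)$. We first show that its length is at most $r$.

Write $\ff=P_0/P_1$ with normalized forms of degree $d$, and take generic $\alpha,\beta\in\C$. The forms $P_0-\alpha P_1$ and $P_0-\beta P_1$ have non-zero reductions, and their resultant has order $r$. Let $x_i$ and $y_j$ be their roots. Factoring the resultant gives
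$$
r=\sum_{i,j}\operatorname{length}\bigl([o,x_i]\cap[o,y_j]\bigr).
$$
If $c\neq o$ is a preimage of $o$, then $R_c$ takes the values $\alpha$ and $\beta$ in directions other than that of $o$. By (B1), these directions contain some $x_i$ and some $y_j$. So the segments in the sum cover $\Lambda$, as required.

Each integral point $a\neq o$ of $\Lambda$ is the outer end of a unit segment of $[o,a]$, and these segments have disjoint interiors. So $\Lambda$ has at most $r+1$ integral points. Hence at most $r+1$ of our cycles meet $\Lambda$.

Now consider a cycle that misses $\Lambda$. For $a$ in the cycle, let $\bD_a$ be the complement of the direction at $a$ that contains $o$. This closed disk misses $\Lambda$, so its image omits $o$. By (B1), $\ff(\bD_a)\subseteq\bD_{\ff(a)}$. Thus the maps $R_a$ are polynomials if we place the direction of $o$ at infinity. One of them has degree at least $2$, and so has a finite critical point. By (B1) and (B2), one of the disks $\bD_a$ contains a critical value of $\ff$.

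The disks of two such cycles are disjoint. Indeed, two of these disks are nested or disjoint. The set $\bD_a-\{a\}$ is open and its orbit omits $o$, so it lies in the Berkovich Fatou set. On the other hand, a periodic point with return degree at least $2$ lies in the Berkovich Julia set \cite{BR10, Ben19}. So the disks cannot be nested. Hence at most $2d-2$ of our cycles miss $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rl}]
Take finitely many independent rescalings with non-monomial limits, and apply Lemma \ref{lem:rlint} to all of them along a common subsequence. If two of the resulting points lay in the same cycle, then (B1) would make the two rescalings dependent. So by Proposition \ref{prop:count}, there are at most $r+2d-1$ of them.
\end{proof}

\end{document}
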